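\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ocone}{opencone}
\DeclareMathOperator{\susp}{susp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\pr}{pr}
\newcommand{\K}{\mathcal K}

\begin{document}
\title[Absolute cones and absolute suspensions]{A classification of high-dimensional absolute cones, and counterexamples to de Groot's absolute suspension conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57P99, 57N15; Secondary 57N20}
\keywords{absolute cone, absolute suspension, homology manifold, homogeneity, disjoint disks property}

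\begin{abstract}
Guilbault showed that an absolute cone of dimension $n\geq5$ need not be a cell. We prove that, for $n\geq40$, the $n$-dimensional absolute cones are exactly the cones on those locally conical closed homology $(n-1)$-manifolds in which every point has contractible complement. Among spaces of Quinn index $1$, the same description holds for all $n\geq5$. We also show that de Groot's absolute suspension conjecture is false in every dimension $n\geq40$. The main tool is an extension theorem for homeomorphisms of contractible homology manifolds which does not assume resolvability.
\end{abstract}
\maketitle

\section{Introduction}

Call a compactum an \emph{absolute cone} if each of its points is the vertex of a cone structure on the whole space. Call it an \emph{absolute suspension} if any two distinct points are the poles of a suspension structure. De Groot \cite{Gr} proposed that these properties characterize cells and spheres.

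\begin{conjecture}\label{c1}
The $n$-sphere is the only absolute suspension of dimension $n$.
\end{conjecture}

\begin{conjecture}\label{c2}
The $n$-cell is the only absolute cone of dimension $n$.
\end{conjecture}

Conjecture \ref{c1} holds for $n\leq3$, by Szyma\'nski \cite{Sz}. Mitchell \cite{Mi} showed that a finite-dimensional absolute suspension is a homology manifold with the homotopy type of a sphere, and Ancel and Bellamy \cite{AB} showed that every homogeneous compact suspension is an absolute suspension.

Guilbault \cite{Gu} settled Conjecture \ref{c2}. It is true for $n\leq4$, given Perelman's theorem, and false for $n\geq5$. His counterexamples are cones on suspended homology spheres, and their interiors are Euclidean spaces. He also found necessary conditions for a space to be an absolute cone. We show that in high dimensions they are sufficient.

\begin{mainthm}\label{A}
Let $n\geq40$. A compactum is an $n$-dimensional absolute cone if and only if it is homeomorphic to $\cone(L)$, where
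\begin{itemize}
\item[$(*)$] $L$ is a locally conical closed homology $(n-1)$-manifold, and $L-z$ is contractible for every $z\in L$.
\end{itemize}
Among homology manifolds with boundary whose interiors have Quinn index $1$, the same equivalence holds for every $n\geq5$.
\end{mainthm}

\begin{mainthm}\label{B}
For each $n\geq40$ there are infinitely many $n$-dimensional absolute suspensions, and infinitely many $(n+1)$-dimensional absolute cones, with no manifold points. In particular, Conjecture \ref{c1} is false for all $n\geq40$.
\end{mainthm}

Both theorems rest on the following one. A \emph{generalized $n$-cell} is a compact contractible homology $n$-manifold whose interior has the disjoint disks property and whose boundary is an ENR and a $Z$-set.

\begin{mainthm}\label{C}
Let $X$ and $Y$ be generalized $n$-cells, $n\geq40$, and let $x\in\Int X$ and $y\in\Int Y$. Every homeomorphism $\partial Y\to\partial X$ extends to a homeomorphism $Y\to X$ taking $y$ to $x$.
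\end{mainthm}

The absolute suspensions in Theorem \ref{B} are homogeneous ENRs which are not manifolds, so they are also counterexamples to the Bing--Borsuk conjecture. Counterexamples to that conjecture in dimensions $\geq6$ were announced by Bryant and Ferry in the preprint \cite{BF}; see \cite{Va}. We have not seen that preprint and do not use it. Homogeneity of homology manifolds with the disjoint disks property is listed as an open problem in \cite{LV}.

To prove Theorem \ref{C}, we improve the control of a homotopy equivalence one coordinate at a time, in the spirit of Chapman \cite{Ch2}. No handles or isotopies are available, so we change the map near a polyhedron instead. This device comes from the Bestvina--Walsh theorem, whose generalization by Bryant, Ferry and Mio \cite{BFM} is our main input. That result stops below the middle dimension, and the new work, in Section \ref{s3}, is to cross it. We borrow Wall's realization of chain complexes \cite{Wa}, and Stallings's idea of treating double points as a problem of lower dimension \cite{St}.

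The bound $40$ comes from the method and has not been optimized. We do not settle Conjecture \ref{c1} for $4\leq n\leq39$, nor the case of Theorem \ref{A} in which $5\leq n\leq39$ and the index is not $1$.

\section{Definitions, notation, and terminology}

\subsection{Cones and homology manifolds}

We write $\cone(L)$, $\ocone(L)$ and $\susp(L)$ for the cone, open cone and suspension of a compactum $L$. A space is \emph{locally conical} if each point is the vertex of an open neighborhood of the form $\ocone(K)$. Polyhedra are compact unless otherwise indicated, and $Q$ is the Hilbert cube. A closed subset is a \emph{$Z$-set} if some homotopy starting at the identity instantly moves the whole space off it.

Homology manifolds are ENRs, and coefficients are integers. A space has the \emph{disjoint disks property} (DDP) if any two maps of a $2$-disk into it can be approximated by maps with disjoint images. The \emph{Quinn index} of a connected homology manifold lies in $1+8\mathbb Z$. It is unchanged on passing to a connected open subset or multiplying by $\mathbb R$, and it equals $1$ for manifolds \cite{Q2}. By the theorems of Quinn and Edwards, a homology manifold of dimension $\geq5$ with index $1$ and the DDP is a manifold \cite{Q2,Da2,DH}.

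\subsection{Marked maps}

From here through Section \ref{s4}, fix $n\geq40$ and put
\[
q=\lfloor (n-1)/2\rfloor\geq19 .
\]
Fix $X,Y,x,y$ and a homeomorphism $\partial Y\to\partial X$ as in Theorem \ref{C}, and put $Z=\partial Y\cup\{y\}$. A map $Y\to X$ is \emph{marked} if it extends this homeomorphism and takes $y$ to $x$. Marked maps $X\to Y$ are defined using the inverse. They exist, since $X$ and $Y$ are absolute retracts. Relative groups of a map always refer to its mapping cylinder.

\begin{lemma}\label{dual}
If $h:Y\to X$ is marked and $U\subseteq X$ is open, then
\[
H_c^{i}(U,h^{-1}U)\cong H_{n+2-i}(U,h^{-1}U),
\]
naturally with respect to inclusions of open sets.
\end{lemma}

\begin{proof}
Both cells are orientable, and $h$ has degree one because it is a homeomorphism on the boundary. Duality gives $H^k_c(U,U\cap\partial X)\cong H_{n-k}(U)$, and likewise for $h^{-1}U$. As for any proper degree one map, $h^*$ is split injective, $h_*$ is split surjective, and $\operatorname{coker}h^*\cong\ker h_*$. These are the relative groups in degrees $k+1$ and $n-k+1$. The boundaries contribute nothing to the relative groups.
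\end{proof}

\subsection{General position}

A compactum $A\subseteq Y$ is \emph{$m$-avoidable} if every map of a polyhedron of dimension $\leq m$ into $Y$ can be approximated by maps missing $A$. We use two known facts.

\begin{itemize}
\item[(G1)] Maps of polyhedra $P,P'$ into $\Int Y$ can be approximated by maps whose images meet in a set of dimension at most $\dim P+\dim P'-n$ \cite{Br}. In particular, $Y$ has the disjoint $q$-disks property.
\item[(G2)] A $2$-avoidable compactum of dimension $d$ in $\Int Y$ is $(n-d-1)$-avoidable. This is Alexander duality combined with the local Hurewicz theorem.
\end{itemize}
Points are $2$-avoidable by the DDP. Hence $Z$ is $(n-1)$-avoidable.

\begin{lemma}\label{avoid}
Let $N$ be a neighborhood of an $m$-avoidable compactum $A$, and let $\gamma>0$. There is a neighborhood $N'$ of $A$ such that every map of an $m$-polyhedron into $Y$ can be moved off $N'$ by a $\gamma$-homotopy whose nonconstant tracks lie in $N$.
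\end{lemma}

\begin{proof}
Fix a cutoff function supported in $N$ and equal to $1$ near $A$. Choose a finely triangulated polyhedron $P'$ and maps $Y\to P'\to Y$ whose composite is very near the identity. Alter the second map slightly so that the image of the $m$-skeleton misses $A$, and let $N'$ be a small neighborhood of $A$ missing that image. Cellular approximation carries any map of an $m$-polyhedron into that image by a uniformly small homotopy. Damp this homotopy by the cutoff function.
\end{proof}

The next lemma is our substitute for an embedding theorem above the middle dimension.

\begin{lemma}\label{nerve}
Let $E$ be a finite simplicial complex of dimension at most $e$, where $3e<2n$. Every map $E\to Y$ can be approximated by a map $j:E\to Y-Z$ such that $j(E)$ is $(n-e-1)$-avoidable and the following holds.

Given a subcomplex $A$, a neighborhood $N$ of $j(A)$, and $\gamma>0$, there are
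\begin{enumerate}
\item a complex $\widehat A$, obtained from a subdivision of $A$ by adding simplices of dimensions between $1$ and $2e-n+1$;
\item an extension $\hat\jmath:\widehat A\to N$ of $j|A$, under which simplices have diameter less than $\gamma$; and
\item a neighborhood $N'$ of $j(A)$ and a map $r:N'\to\widehat A$.
\end{enumerate}
Here $\hat\jmath r$ is $\gamma$-close to the inclusion, and $rj|A$ is homotopic to the inclusion by a homotopy whose tracks have $\gamma$-small images under $\hat\jmath$.
\end{lemma}

\begin{proof}
Consider the countably many simplices of the iterated barycentric subdivisions of $E$. By (G1) and Baire's theorem, a generic map $j:E\to Y-Z$ has $(n-e-1)$-avoidable image and satisfies
\[
\dim(j\sigma\cap j\sigma')\leq\dim\sigma+\dim\sigma'-n
\]
whenever $\sigma$ and $\sigma'$ are disjoint. Since $e+(2e-n)<n$, these intersections are $e$-avoidable by (G2). So a generic $j$ also has no triple points.

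Take a fine iterated barycentric subdivision of $A$, with closed dual cells $D(\sigma)$. Let $\widehat A$ be the nerve of the sets $j(D(v))$, where $v$ runs over the vertices. It contains $A$. A simplex of $\widehat A$ not in $A$ comes from a double point. Its vertices therefore lie in two simplices $\sigma,\sigma'$ such that distinct points of $D(\sigma)$ and $D(\sigma')$ have the same image. Then $(e-\dim\sigma)+(e-\dim\sigma')\geq n$, which gives (1).

Local contractibility gives $\hat\jmath$. Thicken the sets $j(D(v))$ to open sets with the same nerve. Let $N'$ be their union and $r$ a canonical map. The usual small homotopies for canonical maps to nerves give the last assertions.
\end{proof}

\subsection{Controlled maps}

Let $p:W\to M$ be a map to a metric space. An \emph{$\varepsilon$-homotopy over $p$} has tracks whose $p$-images have diameter at most $\varepsilon$. A map $h:V\to W$ is an \emph{$\varepsilon$-equivalence over $p$} if it has a homotopy inverse for which the two homotopies are $\varepsilon$-homotopies over $p$ and $ph$.

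The map $h$ is \emph{$UV^{q-1}(\varepsilon)$ over $p$} if every map of a polyhedron of dimension $\leq q$ into $W$ lifts through $h$ up to $\varepsilon$-homotopy over $p$, relative to any subpolyhedron on which a lift is given. When $p$ is omitted, it is the identity.

A map of compact ANRs is $UV^{q-1}$ if it is $UV^{q-1}(\varepsilon)$ for all $\varepsilon$. Then $h^{-1}U\to U$ is $q$-connected for every open $U$. Such maps include the cell-like maps, and are closed under composition and uniform limits; see \cite{La}.

\begin{theorem}[Bryant--Ferry--Mio \cite{BFM}]\label{bfm}
There is a constant $C$, depending only on $q$, with the following property. Let $V$ be a compact connected ENR with the disjoint $q$-disks property, and let $W$ be a connected polyhedron. A map $V\to W$ which is $UV^{q-1}(\varepsilon)$ over $p$ is $C\varepsilon$-homotopic over $p$ to a $UV^{q-1}$ map.
\end{theorem}

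A compact ENR has a polyhedral mapping cylinder neighborhood, of dimension bounded in terms of its own \cite{Q1}, and the retraction is cell-like. So the theorem also holds when $W$ is a compact connected ENR. We need a relative form, which we deduce from the absolute one.

\begin{corollary}\label{rel}
For a map $h:Y\to X$, the homotopy in Theorem \ref{bfm} can be taken rel $Z$, after increasing $C$.
\end{corollary}

\begin{proof}
It suffices to reach a $UV^{q-1}(\eta)$ map for arbitrary $\eta>0$, since we may then iterate, with $p$ the identity, and pass to the limit. Let $Y^+=Y\cup(Z\times[0,1])$, attached along $Z\times0$.

\smallskip\noindent\textsc{Claim.} \emph{For each $\gamma>0$ there is a $UV^{q-1}(\gamma)$ map $\kappa:Y\to Y^+$, with $\kappa(z)=(z,1)$ on $Z$, whose composite with the collapse $Y^+\to Y$ is $\gamma$-close to the identity.}

Take $m$ large, and a very small deformation $u_s$ of $Y$ rel $Z$ which carries a neighborhood of $Z$ into $Z$. Inside that neighborhood choose open neighborhoods $N_0,\dots,N_m$ of $Z$. We require that $\overline N_{i+1}\subseteq N_i$, that $u_s(N_{i+1})\subseteq N_i$, and that Lemma \ref{avoid} applies to $N_{i+1}\subseteq N_i$ for $q$-polyhedra, with very small homotopies.

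Let $\tau:Y\to[0,1]$ vanish off $N_0$, equal $1$ on $N_m$, and take values in $[i/m,(i+1)/m]$ on $N_i-N_{i+1}$. Put $\kappa=(u_1,\tau)$ on $N_0$ and $\kappa=u_1$ elsewhere.

Given a map into $Y^+$ and a partial lift, collapse the map into $Y$ and join it to the partial lift by $u_s$. On the resulting extension, $\tau$ is at least the desired $[0,1]$-coordinate, up to an error $O(1/m)$. For $i=1,\dots,m-1$ in turn, push off $N_{i+1}$ the part where the desired coordinate is $\leq(i-1)/m$, damping the push to zero where it is $\geq i/m$. This leaves the partial lift fixed and makes $\tau$ correct up to $O(1/m)$. The claim follows.
\smallskip

Let $X^+$ be the mapping cylinder of $h|Z:Z\to X$, and extend $h$ to $h^+:Y^+\to X^+$. Measure size in $X^+$ both by $p$, after collapsing to $X$, and in $X^+/X=\cone(Z)$, with the latter metric multiplied by a very large constant. Since $h^+$ is the identity over $Z\times(0,1]$, it is $UV^{q-1}(2\varepsilon)$ for this control. For small $\gamma$, the map $h^+\kappa$ is $UV^{q-1}(3\varepsilon)$.

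Apply Theorem \ref{bfm} to $h^+\kappa$, and compose with the cell-like collapse $X^+\to X$. We obtain a homotopy from $h$ to a $UV^{q-1}$ map. It has the required size over $p$, and on $Z$ it is arbitrarily small in $X$. Homotopy extension makes it stationary on $Z$, at the cost of an arbitrarily small change in the final map.
\end{proof}

By the theorems of Edwards and Chapman, $X\times Q$ and $Y\times Q$ are Hilbert cubes \cite{Ch1}.

\begin{corollary}\label{section}
There are $UV^{q-1}$ maps $s:X\to X\times Q$ with $\pr_X s$ arbitrarily close to the identity.
\end{corollary}

\begin{proof}
Identify $X\times Q$ with $I^\infty$. For large $m$, the composite $X\to X\times Q\to I^m$ of the zero section and the projection is an arbitrarily fine equivalence over $\pr_X|I^m$. Theorem \ref{bfm} changes it to a $UV^{q-1}$ map $s_m:X\to I^m$. Applied over $I^m$, the theorem changes $(s_m,0)$ to a $UV^{q-1}$ map $s_{m+1}:X\to I^{m+1}$, moving the first $m$ coordinates arbitrarily little. Continue, and take the limit.
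\end{proof}

\section{Improving control in one coordinate}\label{s3}

\subsection{Spaces over a box}

Let $\Omega=B\times[0,T]$ be a finite product of intervals of integer lengths, with the maximum metric, and let $\Lambda\geq1$. In this section \emph{bounded} means bounded in terms of $n$ alone. In particular, bounds do not depend on $\Omega$ or $\Lambda$.

In a \emph{space over $\Omega$}, each point has a position $(b,t)\in\Omega$, and $t$ is its \emph{height}. Cell complexes have bounded dimension. We allow their positions to be constant on open cells. The boundary of a cell must then be at bounded $b$-distance from the cell, and at most boundedly higher.

A map of spaces over $\Omega$ is \emph{vertical} if it changes $b$ by a bounded amount. A vertical map is
\begin{itemize}
\item \emph{level} if it changes $t$ by a bounded amount;
\item \emph{descending} if it increases $t$ by at most a bounded amount;
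\item \emph{coarse}, or \emph{coarsely descending}, if the corresponding condition holds for $t/\Lambda$.
\end{itemize}
The same words apply to homotopies and to homotopy equivalences. Bounded changes of position do not affect them.

A \emph{region} is a box $R=B'\times J$ with $B'$ of bounded size. The interval $J$ has bounded length in the level case, is $[0,t]$ in the descending case, and is $[0,T]$ in the vertical case. In the coarse cases heights are measured in units of $\Lambda$. The part of a space $V$ over $R$ is $V_R$. Groups attached to regions \emph{vanish eventually} if the map induced by a bounded enlargement of the region is always trivial. Eventual connectivity is defined in the same way.

We use three standard principles, for each type of map.
\begin{itemize}
\item[(C1)] Let $m$ be bounded. If a map $V\to W$ is eventually $m$-connected on regions, then maps from complexes of dimension $\leq m$ lift up to homotopy, relative to any given partial lift. If $m$ exceeds the dimensions of $V$ and $W$, the map is an equivalence.
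\item[(C2)] Suppose that $V_R$ and $W_R$ are eventually $1$-connected and that $H_i(W_R,V_R)$ vanishes eventually for $i\leq m$. Then the pairs are eventually $m$-connected, and each class in $H_{m+1}(W_R,V_R)$ is eventually represented by a disk.
\item[(C3)] Equivalences of diagrams induce equivalences of double mapping cylinders.
\end{itemize}
For (C1), induct over skeleta, with one enlargement per dimension, and use that $X$ and $Y$ are dominated by $n$-polyhedra with arbitrarily small homotopies. Statement (C2) is the eventual Hurewicz theorem \cite[\S5]{Q1}. It concerns nested sequences of pairs, so the shape of the regions is immaterial. The usual proof of the gluing lemma gives (C3). We write $V\cup_E W$ for the double mapping cylinder of $V\leftarrow E\to W$.

Fix a $UV^{q-1}$ map $f:X\to\Omega$ and use it to position $X$. Then $X_R$ is $(q-1)$-connected for every open box $R$. Given $h:Y\to X$, write $Y_h$ for $Y$ positioned by $fh$. The goal of this section is the following.

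\begin{proposition}\label{move}
Let $h:Y_h\to X$ be a marked coarse equivalence. Then $h$ is coarsely homotopic rel $Z$ to a map $h''$ such that $h'':Y_{h''}\to X$ is a level equivalence.
\end{proposition}

By Corollary \ref{rel}, we may begin with a map $h$ which is $UV^{q-1}$. Let $G$ be the $11$-skeleton of the unit cubical grid on $B$, placed at height $0$, and let $\widehat G=G\times[0,T]$. Choose $\tilde g:\widehat G\to Y$ with $fh\tilde g$ at distance less than $1$ from the inclusion, and put $g=h\tilde g$. The map $g$ stays fixed when we later change $h$. Over a grid box, $\widehat G$ is $10$-connected. So $g$ is eventually $11$-connected on regions.

\subsection{Presentations}

A \emph{presentation} of a marked map $h$ consists of
\begin{enumerate}
\item a finite complex $E\supseteq G$ over $\Omega$, with a coarsely descending strong deformation retraction onto $G$, ending at a map $\rho$; and
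\item a descending map $j:E\to Y_h$ and a descending homotopy $\omega:hj\simeq g\rho$, such that the induced map $Y_h\cup_E G\to X$ is a descending equivalence.
\end{enumerate}
Its dimension is that of $E$.

For our initial $UV^{q-1}$ map $h$ and a grid box $R$, let $R^+$ be the open $1$-neighborhood of $R$. Let $F_R$ be the homotopy pullback of
\[
\widehat G_R\xrightarrow{\ g\ }X_{R^+}\xleftarrow{\ h\ }Y_{R^+}.
\]
A map into $F=F_\Omega$ is a triple consisting of a map into $\widehat G$, a map into $Y$, and a homotopy in $X$. It has a given type if all three parts do. The map $\tilde g$ defines a section $\widehat G\to F$.

The homotopy fiber of $Y_{R^+}\to X_{R^+}$ is $(q-1)$-connected, and $(X_{R^+},\widehat G_R)$ is $11$-connected. So $F_R$ is simply connected, and the relative Serre spectral sequence gives
\begin{equation}\label{serre}
H_i(\widehat G_R,F_R)\cong H_i(X_{R^+},Y_{R^+})\qquad(i\leq q+11).
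\end{equation}

\begin{lemma}\label{model}
The initial map $h$ has a presentation of dimension at most $q+2$ whose restriction to $G$ is the section.
\end{lemma}

\begin{proof}
Replace $X$ and $Y$ by finely triangulated mapping cylinder neighborhoods. This shows that the algebraic mapping cone of $h$ is level chain equivalent to a finite based free complex $C$ of bounded length, whose basis is positioned in $\Omega$ and whose differential is level.

Over open boxes, the relative homology of $h$ vanishes in degrees $\leq q$. If the lowest module of $C$ is $C_i$, with $i\leq q$, there is therefore a level map $a:C_i\to C_{i+1}$ with $\partial a=1$. We may replace $C$ by the equivalent complex
\[
\cdots\to C_{i+3}\to C_{i+2}\oplus C_i\xrightarrow{(\partial,a)}C_{i+1}\to0 .
\]
After boundedly many steps, $C$ vanishes in degrees $\leq q$. By Lemma \ref{dual}, the relative compactly supported cohomology over open boxes vanishes in degrees $\geq n+2-q$, and hence in degrees $\geq q+4$. So the same argument applies to the dual complex. We may thus assume that $C$ lies in degrees $q+1,q+2,q+3$.

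Following Wall, we build $E$ from $\widehat G$, together with a level map $E\to F$ extending the section. It will have one $(i-1)$-cell for each basis element of $C_i$. Suppose this has been done for $C_{\leq i}$, so that
\[
(Y\cup_E\widehat G,\,Y)\to(X,Y)
\]
realizes the chain map on $C_{\leq i}$ up to level chain homotopy. By \eqref{serre}, for $k\leq q+9$ the groups $H_k(F_R,E_R)$ are eventually isomorphic to the homology of $C/C_{\leq i}$ over $R$ in degree $k+1$. They vanish eventually for $k<i$, and each basis element of $C_{i+1}$ defines a class in degree $i$.

By (C2), that class is represented by an $i$-disk in $F$, with boundary in $E$, over a bounded box. Attach these disks to $E$. By the choice of classes, the new cellular boundary is that of $C$, and the chain homotopy extends.

At the end, $Y\cup_E\widehat G\to X$ is a level chain equivalence, and so a level equivalence by (C2) and (C1). Since $h$ is a coarse equivalence, $H_*(E_R,\widehat G_R)$ vanishes eventually on coarse regions. By (C2) and (C1), $E$ deforms coarsely onto $\widehat G$. Follow this by the descending deformation of $\widehat G$ onto $G$. The resulting retraction is vertically homotopic rel $G$ to the $G$-component of $E\to F$, so we may use it as $\rho$.
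\end{proof}

\subsection{Lowerings}

A \emph{lowering} of a marked map $h$ consists of the following.
\begin{enumerate}
\item A polyhedron $E$ with continuous functions $b:E\to B$ and $\lambda,\mu:E\to[0,T]$, where $\mu\leq\lambda$ and $(\lambda-\mu)/\Lambda$ is bounded. We write $E^\lambda$ and $E^\mu$ for the two resulting spaces over $\Omega$.
\item A descending equivalence $\rho:E^\mu\to G$.
\item A level map $j:E^\lambda\to Y_h$ and a level homotopy $\omega:hj\simeq g(\rho,\lambda)$, such that $Y_h\cup_{E^\lambda}\widehat G\to X$ is a descending equivalence.
\end{enumerate}
Thus $E$, at its actual height $\lambda$, carries the failure of $h$ to be a descending equivalence. At the lower height $\mu$ it carries nothing.

\begin{lemma}\label{cones}
A presentation of dimension $d$ yields the data of a lowering of dimension at most $d+2$, except that $j$ and $\omega$ are only descending.
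\end{lemma}

\begin{proof}
Let $E(t)$ be the smallest subcomplex containing the cells of height $\leq t$. Choose
\[
0=t_0<t_1<\dots<t_m=t_{m+1}=T,
\]
with gaps at most a bounded multiple of $\Lambda$, so that the deformation keeps $E(t_i)$ inside $E(t_{i+1})$.

Let $A_i$ be the mapping cylinder of $\rho:E(t_i)\to G$. The deformation defines a map $A_i\to E(t_{i+1})$ which is the identity on $E(t_i)$. Attach to $E$ the mapping cylinder $D_i$ of this map, reduced along $E(t_i)$. Its free end is a copy of $A_i$. Let $E_+=E\cup D_1\cup\dots\cup D_m$, and let $r:E_+\to E$ be the collapse. Pull back $b$ by $r$, and define two filtrations:
\begin{align*}
E^\lambda_+(t)&=E(t)\cup\bigcup_{t_{i+1}\leq t}D_i,\\
E^\mu_+(t)&=A_i\cup D_1\cup\dots\cup D_{i-1}\quad(t_{i-1}\leq t<t_i),\qquad E_+^\mu(T)=E_+ .
\end{align*}
For $t_{i-1}\leq t<t_i$ we have $E_+^\lambda(t)\subseteq E_+^\mu(t)\subseteq E_+^\lambda(t_{i+1})$. The first filtration deforms vertically onto $E(t)$. Each stage of the second deforms vertically onto a copy of $G$. The bounds are uniform, because the $D_i$ collapse independently. By (C1), $r$ is a descending equivalence for the first filtration, and $\rho r$ is one for the second.

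Replace $E_+$, with both filtrations, by an equivalent simplicial complex of the same dimension. Define $\lambda$ and $\mu$ at the barycenter of a simplex to be the heights at which it enters the two filtrations. Extend $\lambda$, $\mu$ and $b$ linearly over the barycentric subdivision. The sublevel sets of $\lambda$ and $\mu$ deform, within simplices, onto the filtration stages. So by (C1) the descending homotopy types are unchanged. Pull back $j$ and $\omega$ along the resulting equivalence $E_+^\lambda\to E$, and apply (C3).
\end{proof}

\begin{lemma}\label{raise}
The initial map $h$ has a lowering of dimension at most $q+4$.
\end{lemma}

\begin{proof}
Lemmas \ref{model} and \ref{cones} give a descending map $\phi:E^\lambda\to F$. We must deform it, by a descending homotopy, to a level map. The presentation deforms vertically onto $G$, where it is the section. So $\phi$ is vertically homotopic to the level map $\phi'$ obtained by composing $(\rho,\lambda)$ with the section.

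For a grid box $B'\times[u,v]$, consider the square of inclusions among
\[
B'\times[u,v],\qquad B'\times[0,v],\qquad B'\times[u,T],\qquad B'\times[0,T].
\]
Over their open $1$-neighborhoods, $X$ and $Y$ give homotopy pushout squares of $(q-1)$-connected spaces. These squares are $(2q-3)$-cartesian by the Blakers--Massey theorem. The square for $\widehat G$ consists of homotopy equivalences. It follows that
\begin{equation}\label{bm}
F_{B'\times[u,v]}\longrightarrow
\operatorname{holim}\bigl(F_{B'\times[0,v]}\to F_{B'\times[0,T]}\leftarrow F_{B'\times[u,T]}\bigr)
\end{equation}
is $(2q-4)$-connected.

Triangulate $E$ finely. To each simplex assign the smallest grid box containing the $C$-neighborhood of its positions, for a large bounded $C$. Faces receive smaller boxes. On each simplex, $\phi$, $\phi'$ and the vertical homotopy define a map into the right side of \eqref{bm}. Since $q+4\leq2q-4$, induction over skeleta deforms these maps compatibly into the left side. The first component of this deformation is the required descending homotopy. A final level homotopy restores the $\widehat G$-component to $(\rho,\lambda)$.
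\end{proof}

We now carry out a lowering inside $Y$. Along the way we keep track of the following property of $h$.
\begin{itemize}
\item[(R)] The pairs $\bigl((Y_h)_{B'\times[0,t]},\,(Y_h)_{B'\times[t-1,t]}\bigr)$ are eventually $13$-connected.
\end{itemize}
The initial map has this property, since $fh$ is $UV^{q-1}$.

\begin{lemma}\label{push}
Suppose a marked map $h$ satisfies \textup{(R)} and has a lowering of dimension at most $e$, where $e\leq q+4$. Then $h$ is coarsely homotopic rel $Z$ to a map $h'$ satisfying \textup{(R)}, for which there are spaces $V\subseteq W$ over $\Omega$ and a descending equivalence $w:W\to Y_{h'}$ such that
\begin{enumerate}
\item $h'w|V:V\to X$ is a descending equivalence; and
\item $W$ is obtained from $V$ by attaching finitely many cells of dimension at most $2e-n+3$, and $W=V$ if $2e<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $fh=(b,\ell)$. Triangulate $E$ finely and perturb $j$ as in Lemma \ref{nerve}. Then $j(E)$ is $13$-avoidable. After bounded changes we may assume that $E^\lambda$ is positioned by $fhj$, and still $\mu\leq\lambda$. Choose subcomplexes $E_0\subseteq\dots\subseteq E_T=E$ such that $E_k$ contains $\{\mu\leq k\}$ and $\mu-k$ is bounded above on $E_k$.

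Apply Lemma \ref{nerve} with $A=E$. The added simplices have dimension at most $8$, and $g$ is eventually $11$-connected. So $\rho$ and $\omega$ extend over them. Pull the extensions back by $r$ to a neighborhood of $j(E)$. This changes the data on $E$ only by a level homotopy. Now use the extended $\omega$, damped by a cutoff function, to change $h$ by a level homotopy. We may then assume that
\[
h=g(\bar\rho,\ell)\quad\text{on an open neighborhood }N\subseteq Y-Z\text{ of }j(E),
\]
where $\bar\rho:N\to G$ is vertical, $\rho=\bar\rho j$, and $\omega$ is constant.

\smallskip\noindent\emph{The new map.}
Starting from $N_{T+1}=N$ and working downward, choose open neighborhoods $N_k$ of $j(E_k)$ with $\overline N_k\subseteq N_{k+1}$. We require that Lemma \ref{nerve} provides maps
\[
N_k\xrightarrow{\ r_k\ }\widehat E_k\xrightarrow{\ \hat\jmath_k\ }N_{k+1},
\]
and that Lemma \ref{avoid} applies to $N_k\subseteq N_{k+1}$ for $13$-polyhedra. Take the neighborhoods so thin, and the errors so small, that the homotopies at stage $k$ stay in $N_{k+1}$ and all errors in $(b,\ell)$ add up to less than $1$.

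Choose a continuous $\nu:Y\to[0,T]$ with $\nu\leq k$ on $N_k$ and $\nu\geq k$ off $N_k$, for $0\leq k\leq T$. Put
\[
\psi=\min(\ell,\nu),\qquad
h'=\begin{cases}g(\bar\rho,\psi)&\text{on }N,\\ h&\text{off }\overline N_T.\end{cases}
\]
Since $(\lambda-\mu)/\Lambda$ is bounded, so is $(\ell-\psi)/\Lambda$. Interpolating between $\ell$ and $\psi$ gives a coarse homotopy from $h$ to $h'$ rel $Z$. Up to a bounded error, $Y_{h'}$ is positioned by $(b,\psi)$. Its sublevel sets are therefore interleaved with the open sets
\[
O_k=\{\ell<k\}\cup N_k .
\]

\smallskip\noindent\emph{The spaces $V$ and $W$.}
Adjust the maps $r_{k+1}\hat\jmath_k:\widehat E_k\to\widehat E_{k+1}$, by homotopies which are small in $Y$, so that they are cellular and restrict to the inclusions $E_k\subseteq E_{k+1}$. Let $S$ be their mapping telescope, with telescope coordinate $\tau\in[0,T]$. Let $S_0\subseteq S$ be the telescope of the $E_k$.

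Sufficiently close maps into an ENR are canonically homotopic. So the $\hat\jmath_k$ extend to a map $S\to Y$ which is given by $j$ on $S_0$ and takes $\{\tau\leq k\}$ into $N_{k+1}$. Pull back $(b,\ell)$ to $S$, and put $\ell'=\min(\ell,\tau)$. With superscripts indicating heights, define
\[
V=Y_h\cup_{S_0^\ell}S_0^{\ell'},\qquad W=Y_h\cup_{S^\ell}S^{\ell'} .
\]
Let $w:W\to Y_{h'}$ be the natural descending map. The telescope and the double mapping cylinder each add one to the dimensions of the extra simplices. This proves (2).

The projection $S_0\to E$ gives descending equivalences $S_0^\ell\to E^\lambda$ and $S_0^{\ell'}\to E^\mu$. By (C3) and the definition of a lowering,
\[
V\simeq Y_h\cup_{E^\lambda}E^\mu\simeq Y_h\cup_{E^\lambda}\widehat G\simeq X .
\]
This equivalence and $h'w|V$ differ only in the height inserted into $g(\bar\rho,\cdot)$. Linear interpolation gives a descending homotopy between them, which proves (1).

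To see that $w$ is an equivalence, note that $O_k$ is the homotopy pushout of
\[
\{\ell<k\}\longleftarrow N_k\cap\{\ell<k\}\longrightarrow N_k .
\]
Up to interleaving, the sublevel set of $W$ is the same pushout with $S_{\leq k}=\{\tau\leq k\}$ in place of $N_k$. In the sequence
\[
N_k\to S_{\leq k}\to N_{k+1}\to S_{\leq k+1},
\]
both composites of consecutive maps are homotopic to inclusions. All of these maps and homotopies are small in $Y$, and change $(b,\ell)$ by a bounded amount. They induce maps between the two pushouts which are homotopy inverses after a bounded enlargement of the region. If that enlargement reaches height $T$, both spaces are vertically equivalent to $Y$. So (C1) applies.

\smallskip\noindent\emph{Property \textup{(R)}.}
Consider a disk of dimension $\leq13$ in $\{\psi\leq t\}$, over a bounded box in $B$, with boundary in $\{\psi\geq t-1\}$. Choose a subpolyhedron of the disk which contains the part where $\ell\leq t-2$ and lies in the part where $\ell<t-1$. It misses the boundary.

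By (R) for $h$, this subpolyhedron can be deformed rel its frontier, within $\{\ell\leq t+C\}$, into $\{\ell\geq t-C\}$, for a bounded $C$. Since $\psi\leq\ell$, the deformation stays in $\{\psi\leq t+C\}$. Now put $k=\lfloor t\rfloor-3$. If $k\geq0$, push the disk off $N_k$ by a small homotopy within $N_{k+1}$. This does not move the boundary, and afterwards $|\psi-t|$ is bounded on the whole disk.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Apply Lemma \ref{push} to the lowering of Lemma \ref{raise}. We obtain $h'$, $V$ and $W$, where the cells of $W-V$ have dimension at most $2(q+4)-n+3\leq10$.

\medskip\noindent\textsc{Claim 1.} \emph{The map $h'$ has a presentation of dimension at most $11$.}

Lift $g|G$ through the equivalence $V\to X$, and make the lift an inclusion by a mapping cylinder. On descending regions, $(V,G)$ is eventually $11$-connected. The same holds for $(V\cup_GP,P)$, for any complex $P\supseteq G$: cut a disk along $G$ and compress the part in $V$.

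By induction on dimension, we may therefore deform the attaching maps of the cells of $W-V$ into $G$ and the earlier cells. This gives a descending equivalence $W\simeq V\cup_GP$ rel $V$, where $P$ is $G$ with finitely many cells of dimension $\leq10$ attached.

Since $h'$ is a coarse equivalence, the coarsely descending regions of $W$ are eventually $(q-1)$-connected. Those of $P$ are therefore eventually $10$-connected, as are those of $G$. By (C1), $P$ has a coarsely descending strong deformation retraction onto $G$.

Let $j$ be the composite $P\to W\to Y_{h'}$. The connectivity of the regions of $X$ provides $\omega$. By (C3), $V\to Y_{h'}\cup_PG$ is a descending equivalence. Hence so is $Y_{h'}\cup_PG\to X$.

\medskip\noindent\textsc{Claim 2.} \emph{The map $h'$ is coarsely homotopic rel $Z$ to a descending equivalence $h''$ satisfying \textup{(R)}.}

Apply Lemma \ref{cones} to this presentation. The resulting polyhedron has dimension at most $13$. By (R) and induction over the skeleta of a fine triangulation, a descending homotopy makes $j$ level. The connectivity of the regions of $X$ then allows us to make $\omega$ level, rel its ends. So $h'$ has a lowering of dimension at most $13$. Since $26<n$, Lemma \ref{push} now gives $W=V$, which proves the claim.

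\medskip\noindent\textsc{Claim 3.} \emph{The map $h''$ is a level equivalence.}

Let $\K_*(R)$ and $\K_c^*(R)$ be the relative homology and the relative compactly supported \v Cech cohomology of $h''$ over $R$. Let $B'$ be a bounded open box. Since $h''$ is a descending equivalence, the groups
\[
\K_*(B'\times[0,t)),\quad\K_*(B'\times[0,T]),\quad\K_c^*(B'\times[0,T]),\quad\K_c^*(B'\times[0,t])
\]
vanish eventually. For the last group, this means enlarging $B'$ and decreasing $t$. The exact sequence
\[
\K_c^{i-1}(B'\times[0,t])\to\K_c^i(B'\times(t,T])\to\K_c^i(B'\times[0,T])
\]
shows that its middle term vanishes eventually. By Lemma \ref{dual}, so does $\K_*(B'\times(t,T])$. The Mayer--Vietoris sequence now gives eventual vanishing of $\K_*(B'\times(u,v))$.

The descending regions of $Y_{h''}$ are eventually $1$-connected, since those of $X$ are. By (R), so are the level regions. Now (C2) and (C1) finish the proof.
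\end{proof}

\section{Homeomorphisms of generalized cells}\label{s4}

\begin{proposition}\label{squeeze}
Let each of $Q_1,Q_2$ be a Hilbert cube or a point. Given $\varepsilon>0$, there is $\delta>0$, depending only on $n$, $Q_1$ and $\varepsilon$, with the following property.

Suppose that $f=(f_1,f_2):X\to Q_1\times Q_2$ is $UV^{q-1}$ and that $h:Y\to X$ is a marked $\delta$-equivalence over $f_1$. Then, for every $\eta>0$, $h$ is $\varepsilon$-homotopic over $f_1$, rel $Z$, to an $\eta$-equivalence over $f$.
\end{proposition}

\begin{proof}
Choose $a$ coordinates of $Q_1$ such that sufficiently fine control in them implies $\varepsilon$-control in $Q_1$. Extend them to a list of $m$ coordinates which does the same for $\eta$ and $Q_1\times Q_2$. The resulting map $X\to I^m$ is $UV^{q-1}$.

Suppose $h$ has control $\varepsilon_i\leq1$ in coordinate $i$, and single out coordinate $k$. Rescale each other coordinate to have length $\lfloor1/\varepsilon_i\rfloor$. Give coordinate $k$ a large integer length $T$, and take $\Lambda=T\varepsilon_k$. Proposition \ref{move} changes $h$ by a homotopy of size at most $C\varepsilon_i$ in each coordinate $i$. The new map has control $C/T$ in coordinate $k$, and $C\varepsilon_i$ in the others. The constant $C$ depends only on $n$.

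Do this for $k=1,\dots,m$ in turn, with very large values of $T$. The final control is as fine as we please. The first $a$ steps move the first $a$ coordinates by at most $aC^a$ times their initial control, and this is small if $\delta$ is small. The remaining steps move those coordinates as little as we please.
\end{proof}

\begin{lemma}\label{swap}
Given $X$ and $\varepsilon>0$, there is $\delta>0$ with the following property. If $h:Y\to X$ is a marked $\delta$-equivalence, then for every $\eta>0$ there is a marked $\eta$-equivalence $k:X\to Y$ with $hk$ within $\varepsilon$ of the identity.
\end{lemma}

\begin{proof}
Let $Q_1=X\times Q$, with the maximum metric. Choose, in this order:
\begin{itemize}
\item $\delta_1<\varepsilon/4$, given by Proposition \ref{squeeze} for $Q_1$ and $\varepsilon/4$;
\item a $UV^{q-1}$ map $s:X\to Q_1$ with $\pr_Xs$ within $\delta_1/10$ of the identity;
\item $\delta_2$, given by Proposition \ref{squeeze} for $Q_1$ and $\delta_1/10$;
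\item $\delta_3<\delta_1/10$, such that $s$ takes $\delta_3$-small sets to $\delta_2$-small sets;
\item $\delta<\delta_3/20$, such that for every $\delta$-equivalence $h$, the map $h\times1$ is within $\delta_3/10$ of a homeomorphism $\theta:Y\times Q\to X\times Q$.
\end{itemize}
The last choice is Ferry's approximation theorem for Hilbert cube manifolds \cite{Fe}.

Given $h$ and $\eta$, use Corollary \ref{section} to choose a $UV^{q-1}$ map $\sigma:Y\to Y\times Q$, and write $\theta\sigma=(\pi,\beta)$. Take $\pr_Y\sigma$ within $\eta/3$ of the identity, and so close to it that $\pi$ is within $\delta_3/5$ of $h$.

By homotopy extension, a controlled inverse of $h$ can be changed to a marked map $k_0$, with $hk_0$ within $3\delta$ of the identity, which is a $\delta_3$-equivalence over $\pi$. It is then a $\delta_2$-equivalence over $s\pi$.

We apply Proposition \ref{squeeze} twice, with the roles of $X$ and $Y$ exchanged. First use the $UV^{q-1}$ map
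\[
(s\pi,\beta)=(s\times1)\theta\sigma:Y\to Q_1\times Q .
\]
It changes $k_0$, by a $(\delta_1/10)$-homotopy over $s\pi$, to a $(\delta_1/10)$-equivalence $k_1$ over $(s\pi,\beta)$. By the choice of $s$, this homotopy has size at most $3\delta_1/10$ over $\pi$, and $k_1$ is a $\delta_1$-equivalence over $(\pi,\beta)$.

Next use $(\pi,\beta):Y\to Q_1$, with $Q_2$ a point. It changes $k_1$, by an $(\varepsilon/4)$-homotopy over $(\pi,\beta)$, to an arbitrarily fine equivalence $k$ over $\theta\sigma$. Since $\theta$ is a homeomorphism, we can make $k$ an $(\eta/3)$-equivalence over $\pr_Y\sigma$, and so an $\eta$-equivalence. The total displacement shows that $hk$ is within $\varepsilon$ of the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Every marked map is a homotopy equivalence. Apply Proposition \ref{squeeze} with $Q_1$ a point and $f_2$ a map from Corollary \ref{section}. This shows that marked $\delta$-equivalences $Y\to X$ exist for every $\delta>0$.

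Starting from one of these, Lemma \ref{swap} gives marked maps
\[
h_1:Y\to X,\quad h_2:X\to Y,\quad h_3:Y\to X,\ \dots
\]
with $h_ih_{i+1}$ within $\varepsilon_i<2^{-i}$ of the identity. Once $h_i$ is known, choose $\varepsilon_{i+1}$ so small that $h_i$ takes $\varepsilon_{i+1}$-close points to $2^{-i}$-close points. Then construct $h_{i+1}$ fine enough for the lemma to apply to it with $\varepsilon_{i+1}$.

Both $h_i$ and $h_{i+2}$ are within $2^{-i}$ of $h_ih_{i+1}h_{i+2}$. So the odd and the even subsequences converge uniformly. Their limits are marked and are inverse to each other.
\end{proof}

\section{Absolute cones}

Let $n\geq5$, and let $L$ satisfy $(*)$. Given $z\in L$, remove a smaller open cone from a cone neighborhood of $z$, so that
\[
L=D\cup_K\cone(K),
\]
with $z$ the vertex and $K$ bicollared. Then $K$ is a closed homology $(n-2)$-manifold, and $D$ is a compact homology $(n-1)$-manifold with boundary $K$ \cite{Ra}. Moreover, $D\simeq L-z$ is contractible.

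We use two results of Daverman \cite{Da1}, \cite[\S26]{Da2}. The product of $\mathbb R$ with a homology manifold of dimension $\geq3$ has the disjoint arc-disk property. The product of $\mathbb R$ with an ENR having that property has the DDP.

\begin{lemma}\label{cells}
Both $\cone(L)$ and $\cone(D)$ are generalized $n$-cells with boundary $L$. The vertex of $\cone(D)$ is the boundary point $z$.
\end{lemma}

\begin{proof}
Since $L-z$ is contractible, $L$ has the homology of $S^{n-1}$, and it is simply connected by van Kampen's theorem. So $\cone(L)$ is a homology $n$-manifold with collared boundary $L$.

Cover $L$ by finitely many open cones. Away from their vertices, $L$ is locally the product of $\mathbb R$ with a homology $(n-2)$-manifold. Arcs can be moved off the vertices. So $L$ has the disjoint arc-disk property, and $L\times\mathbb R$ has the DDP. Since $L$ is simply connected, disks can be moved off the vertex of $\ocone(L)$. Hence $\ocone(L)$ has the DDP.

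Since $D$ is contractible, $\cone(D)$ has trivial local homology at its vertex. It is therefore a homology $n$-manifold with boundary $D\cup\cone(K)=L$. Its interior, $\Int D\times(0,1)$, is open in $L\times\mathbb R$ and so has the DDP.

To see that the boundary is a $Z$-set, use a contraction of $D$ to push the subcone of radius $s$ into the copy of $D$ at radius $s$. Then push away from $K$ along its collar, and away from the base along cone lines. As $s\to0$ these maps can be made to tend continuously to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Necessity is due to Guilbault. In \cite[\S3]{Gu} he proves that an $n$-dimensional absolute cone is the cone on its boundary $L$, and that $L$ is a locally conical homology $(n-1)$-manifold. In proving that $L$ is simply connected, he shows that each $L-z$ is contractible.

Conversely, suppose $L$ satisfies $(*)$, and let $X=\cone(L)$.

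\medskip\noindent\textbf{Case 1.} \emph{$n\geq40$.}

By Theorem \ref{C}, a self-homeomorphism of $X$ takes the vertex to any given interior point. For $z\in L$, Theorem \ref{C} and Lemma \ref{cells} extend the identity of $L$ to a homeomorphism $\cone(D)\to X$. It takes the vertex to $z$.

\medskip\noindent\textbf{Case 2.} \emph{$n\geq5$, and $M=\Int X$ has index $1$.}

Here $M$ is a contractible manifold which is simply connected at infinity, so $M\approx\mathbb R^n$ \cite{St,Si}. As in \cite{Gu}, compactly supported homeomorphisms of $M$ take care of the interior points. For $z\in L$ we show that $X-z\approx D\times[0,\infty)$. Taking one-point compactifications then completes the proof.

Let $L\times[0,1)$ be the radial collar of $\partial X$. Write $L-z=D\cup(K\times[0,\infty))$, and put $D_a=D\cup(K\times[0,a))$. Given a compact set $A\subseteq X-z$, choose $a$ and $\varepsilon$ so that
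\[
V=(L-\overline D_a)\times[0,\varepsilon)
\]
misses $A$, and put $U=D_{a+3}\times[0,1)$. By straightening the corner along $K$, we see that $U$ is an open collar on $D$. These collars, for different $a$, can be parametrized to agree near $D$. Put
\[
R_U=\overline D_{a+2}\times(0,\tfrac12],\qquad R_V=(L-D_{a+1})\times(0,\tfrac\varepsilon2].
\]
Pushing along cone lines shows that $M-R_U$, $M-R_V$, $(U\cap M)-R_U$ and $(V\cap M)-R_V$ are all contractible.

Triangulate $M$ so that every simplex outside a finite subcomplex $P$ lies in $R_U$ or in $R_V$. Let $J$ consist of the $2$-skeleton of $P$ and the simplices in $R_V$. Let $J'$ be the complementary complex in the barycentric subdivision. It lies in the union of $R_U$ and a finite $(n-3)$-complex.

Stallings's engulfing theorem \cite{St}, applied in $M-R_V$ and in $M-R_U$, moves $V$ over $J$ and $U$ over $J'$ by compactly supported homeomorphisms. Stretching along the join lines near $P$ makes the two images cover $M$. Hence a compactly supported homeomorphism of $M$ carries $U$ to an open collar on $D$ which contains $A$.

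We finish with Brown's monotone union argument \cite{Bro}. Given one such collar and a closed subcollar, choose another collar containing a slightly larger subcollar and any prescribed compact set. Shrink the given subcollar into the neighborhood of $D$ where the two parametrizations agree, and then expand it again. This reparametrizes the new collar to agree with the old one on that subcollar. An increasing sequence of such subcollars exhausts $X-z$ and gives the required homeomorphism.
\end{proof}

\begin{remark}
In $(*)$ it is not enough to ask that $L$ be a homotopy sphere. Let $D$ be a regular neighborhood in $\mathbb R^{n-1}$, $n\geq6$, of a finite acyclic $2$-complex which is not simply connected. Then $L=D\cup\cone(\partial D)$ is a polyhedral homology manifold with the homotopy type of $S^{n-1}$. The complement of the vertex is not contractible, so $\cone(L)$ is not an absolute cone.
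\end{remark}

\section{Counterexamples to the absolute suspension conjecture}

\begin{theorem}\label{susp}
Let $n\geq40$, and let $L$ be a closed homology $(n-1)$-manifold homotopy equivalent to $S^{n-1}$. If $\ocone(L)$ has the DDP, then $\susp(L)$ is an absolute suspension.
\end{theorem}

\begin{proof}
The space $\cone(L)$ is a generalized $n$-cell, so $\ocone(L)$ is homogeneous by Theorem \ref{C}. The complement of either pole in $\susp(L)$ is a copy of $\ocone(L)$. So the homeomorphisms fixing one pole act transitively on its complement, and in particular $\susp(L)$ is homogeneous. Given two distinct points, move the first to the south pole. Then, keeping that pole fixed, move the second to the north pole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $i\in1+8\mathbb Z$. Bryant, Ferry, Mio and Weinberger \cite{BFMW} construct a closed homology $(n-3)$-manifold $\Sigma_i$ of index $i$ which is homotopy equivalent to $S^{n-3}$. (Their erratum adds the hypothesis that the homotopy type admits a degree one normal map from a manifold. The sphere satisfies it.)

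Let $L_i$ be the double suspension of $\Sigma_i$. Then
\[
\ocone(L_i)\approx\ocone(\Sigma_i)\times\mathbb R^2
\]
has the DDP, by Daverman's results. By Theorem \ref{susp}, $S_i=\susp(L_i)$ is an $n$-dimensional absolute suspension.

Every point of $S_i$ is a pole of a suspension structure. So $S_i$ is locally conical, and each point has contractible complement. By Theorem \ref{A}, $\cone(S_i)$ is an absolute cone.

Each of $S_i$ and $\ocone(S_i)$ contains an open set which is the product of $\Sigma_i$ with a Euclidean space. Both therefore have index $i$. Different values of $i$ give nonhomeomorphic spaces, and for $i\neq1$ they contain no open subset which is a manifold.
\end{proof}

\begin{thebibliography}{BFMW}

\bibitem[AB]{AB} F. D. Ancel and D. P. Bellamy, \emph{On homogeneous locally conical spaces}, Fund. Math. 241 (2018); arXiv:1607.00103.

\bibitem[Bro]{Bro} M. Brown, \emph{The monotone union of open $n$-cells is an open $n$-cell}, Proc. Amer. Math. Soc. 12 (1961), 812--814.

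\bibitem[Br]{Br} J. L. Bryant, \emph{General position theorems for generalized manifolds}, Proc. Amer. Math. Soc. 98 (1986), 667--670.

\bibitem[BF]{BF} J. Bryant and S. Ferry, \emph{An alpha approximation theorem for homology manifolds}, preprint.

\bibitem[BFM]{BFM} J. Bryant, S. Ferry and W. Mio, \emph{$UV^k$-mappings on homology manifolds}, Algebr. Geom. Topol. 13 (2013), 2141--2170.

\bibitem[BFMW]{BFMW} J. Bryant, S. Ferry, W. Mio and S. Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. 143 (1996), 435--467; erratum, Ann. of Math. 200 (2024), no. 2.

\bibitem[Ch1]{Ch1} T. A. Chapman, \emph{Lectures on Hilbert cube manifolds}, CBMS Regional Conf. Ser. in Math. 28, Amer. Math. Soc., 1976.

\bibitem[Ch2]{Ch2} T. A. Chapman, \emph{Approximation results in topological manifolds}, Mem. Amer. Math. Soc. 34 (1981), no. 251.

\bibitem[Da1]{Da1} R. J. Daverman, \emph{Detecting the disjoint disks property}, Pacific J. Math. 93 (1981), 277--298.

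\bibitem[Da2]{Da2} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[DH]{DH} R. J. Daverman and D. M. Halverson, \emph{The cell-like approximation theorem in dimension $5$}, Fund. Math. 197 (2007), 81--121.

\bibitem[Fe]{Fe} S. Ferry, \emph{The homeomorphism group of a compact Hilbert cube manifold is an ANR}, Ann. of Math. 106 (1977), 101--119.

\bibitem[Gr]{Gr} J. de Groot, \emph{On the topological characterization of manifolds}, Proc. Third Prague Topological Symposium (1971), Academia, 1972, 155--158.

\bibitem[Gu]{Gu} C. R. Guilbault, \emph{A solution to de Groot's absolute cone conjecture}, Topology 46 (2007), 89--102; arXiv:math/0507395.

\bibitem[La]{La} R. C. Lacher, \emph{Cell-like mappings and their generalizations}, Bull. Amer. Math. Soc. 83 (1977), 495--552.

\bibitem[LV]{LV} M. Land and M. Volpe, \emph{Homology manifolds via six functor formalisms}, arXiv:2607.00236.

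\bibitem[Mi]{Mi} W. J. R. Mitchell, \emph{Absolute suspensions and cones}, Fund. Math. 101 (1978), 241--244.

\bibitem[Q1]{Q1} F. Quinn, \emph{Ends of maps, I}, Ann. of Math. 110 (1979), 275--331.

\bibitem[Q2]{Q2} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987), 285--291.

\bibitem[Ra]{Ra} F. Raymond, \emph{Separation and union theorems for generalized manifolds with boundary}, Michigan Math. J. 7 (1960), 7--21.

\bibitem[Si]{Si} L. C. Siebenmann, \emph{On detecting Euclidean space homotopically among topological manifolds}, Invent. Math. 6 (1968), 245--261.

\bibitem[St]{St} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962), 481--488.

\bibitem[Sz]{Sz} A. Szyma\'nski, \emph{Remarks on the absolute suspension}, Fund. Math. 86 (1974), 157--161.

\bibitem[Va]{Va} V. Valov, \emph{Homogeneous locally compact spaces}, arXiv:2401.00341.

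\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Finiteness conditions for CW complexes. II}, Proc. Roy. Soc. London Ser. A 295 (1966), 129--139.

\end{thebibliography}
\end{document}
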